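\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\s}{\mathbf s}
\newcommand{\w}{\mathbf w}
\newcommand{\D}{\mathfrak D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Gr}{Gr}
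\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\CC}{CC}

\title{Scattering Diagrams of Jacobi-Finite Quivers with Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quiver with potential whose Jacobian algebra is finite dimensional, we prove that the stability and Donaldson--Thomas scattering diagrams have finitely many incoming walls, with bounds given by the Cartan matrix. Both diagrams are therefore specializations of diagrams defined combinatorially by a larger quiver. We deduce that the theta functions of the stability scattering diagram are Laurent polynomials and span a finitely generated algebra. Every Caldero--Chapoton function is a finite combination of them, with Euler characteristics of moduli spaces as coefficients. The Kontsevich--Soibelman conjecture predicts that, up to central terms, the quiver need not be enlarged when the potential is non-degenerate. We determine when its conclusion holds in the Jacobi-finite case, and give a counterexample with three vertices.
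\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gross--Hacking--Keel--Kontsevich \cite{GHKK} constructed canonical bases for a large class of the cluster algebras of Fomin--Zelevinsky \cite{FZ}. The basis elements (the \textit{theta functions}) count broken lines in the \textit{cluster scattering diagram} $\D_\s$ of a seed $\s$. This diagram usually has infinitely many walls, but it is generated by finitely many of them (the \textit{incoming walls}), one for each vertex of the quiver.

A potential $\w$ on the quiver gives a second diagram, Bridgeland's \textit{stability scattering diagram} $\D_{\s,\w}$ \cite{Br}, whose walls count semistable modules over the Jacobian algebra $J$. Two questions about it motivate Mou's paper \cite{Mou}. How is it related to $\D_\s$? And what do theta functions other than cluster monomials mean in terms of modules?

The two diagrams agree for acyclic quivers \cite{Br}. More generally they agree for non-degenerate potentials on quivers with a green-to-red sequence, by Mou \cite{Mou} and Qin \cite{Qin}. Once-punctured closed surfaces are treated in \cite{Mou,CMQ} and certain orbifolds in \cite{LM}. These results use mutation sequences or the geometry of a surface. In this paper we assume only that $J$ is finite dimensional. The quiver may have loops and 2-cycles, and the potential may be degenerate.

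For a primitive dimension vector $n$, let $f_n\in 1+x^n\C[[x^n]]$ be the function on the incoming wall $n^\perp$ of $\D_{\s,\w}$ (Section \ref{initial}). Let $c_{ij}$ be the dimension at the vertex $i$ of the projective $J$-module $P_j$. Our first main result is the following.

\begin{theorem}\label{main1}
Suppose that $J$ is finite dimensional. Then every $f_n$ is a polynomial in $x^n$ with integer coefficients, and
\[
n_i\,n_j\deg f_n\le c_{ij}\qquad\text{for all } i,j.
\]
In particular $f_n=1$ for all but finitely many $n$, and $\D_{\s,\w}$ is a specialization of the cluster scattering diagram of a finite quiver.
\end{theorem}

The same estimate that bounds the incoming walls also bounds broken lines. In the next theorem, $\vartheta_m$ denotes a theta function of $\D_{\s,\w}$ with principal coefficients $t$. For a non-degenerate potential on a quiver with a green-to-red sequence, these are the theta functions of \cite{GHKK}.

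\begin{theorem}\label{main2}
Suppose that $J$ is finite dimensional.
\begin{enumerate}
\item Every $\vartheta_m$ is a Laurent polynomial with integer coefficients.
\item The $\vartheta_m$ form a basis of a finitely generated $\Z[t]$-algebra.
\item Let $\varphi\colon I^0\to I^1$ be a radical morphism of injective $J$-modules, with kernel $X$ and index $m$. Its Caldero--Chapoton function has the expansion
\[
z^m\sum_d\chi(\Gr_dX)\,x^d=\sum_{0\le d\le\dv X}\chi\big(\mathcal P_d(\varphi)\big)\,t^d\,\vartheta_{m+p^*(d)},
\]
where $\mathcal P_d(\varphi)$ is the moduli space of framed modules defined in Section \ref{cluster}.
\end{enumerate}
\end{theorem}

Choosing one $\varphi$ for each $m$ turns (iii) into a unitriangular system. It determines all theta functions from Euler characteristics of moduli spaces, which is our answer to the second question.

In Donaldson--Thomas theory one compares the diagram $\D^{\mathrm{DT}}_{\s,\w}$, defined with Behrend weights, to a signed version $\D^{\mathrm{In}}_\s$ of the cluster scattering diagram. The incoming walls of $\D^{\mathrm{DT}}_{\s,\w}$ are recorded by numbers $\Omega(d)$, often called attractor invariants.

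\begin{theorem}\label{main3}
Suppose that $\w$ is polynomial and $J$ is finite dimensional. Then all $\Omega(d)$ are non-negative integers, and for every primitive $n$
\[
n_i\,n_j\sum_{k\ge1}k^2\,\Omega(kn)\le c_{ij}\qquad\text{for all }i,j.
\]
Consequently $\D^{\mathrm{DT}}_{\s,\w}$ is the specialization, with all coefficients equal to $1$, of $\D^{\mathrm{In}}_{\tilde\s}$ for the finite seed $\tilde\s$ which has $\Omega(d)$ elements over each $d$.
\end{theorem}

Every Jacobi-finite potential is right-equivalent to a polynomial one \cite{HZ}. For symmetric quivers, where there is no wall-crossing, the finiteness and positivity in Theorem \ref{main3} are due to Davison \cite{Dav}, and we use his perverse sheaf argument. For contraction algebras of irreducible flopping curves the bound is an equality, by Toda's formula \cite{Toda}.

Kontsevich and Soibelman expected much more for non-degenerate potentials. We state their conjecture \cite[Conjecture 3.3.4]{KS} in the form given in \cite[Section 5]{Mou}, together with the analogue proposed there.

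\begin{conjecture}\label{conj}
Let $\w$ be a non-degenerate polynomial potential on a 2-acyclic quiver. Then $\D^{\mathrm{DT}}_{\s,\w}$ and $\D^{\mathrm{In}}_\s$ differ by a central element, and so do $\D_{\s,\w}$ and $\D_\s$.
\end{conjecture}

Corollary \ref{criterion} gives a necessary and sufficient condition for the first assertion when $J$ is finite dimensional. The condition can fail.

\begin{theorem}\label{main4}
Let $Q$ be the oriented triangle with $2$, $3$ and $3$ arrows. There is no potential for which $\D_{\s,\w}$ and $\D_\s$ differ by a central element. Moreover, $Q$ has a non-degenerate Jacobi-finite polynomial potential, and for it both assertions of Conjecture \ref{conj} are false.
\end{theorem}

So Theorems \ref{main1} and \ref{main3} are a corrected form of the conjecture, and the enlargement of the seed cannot be avoided. Non-zero attractor invariants of oriented triangles are familiar in physics; see \cite{DeMo,BB,MP}. What Theorem \ref{main4} adds is that the obstruction occurs for every potential, and within the Jacobi-finite class. For infinite dimensional $J$ we obtain only the partial result of Theorem \ref{incoming}, and we do not classify the quivers which satisfy the conjecture.

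Section \ref{general} fixes notation for scattering diagrams and theta functions. Section \ref{review} recalls the diagrams of a quiver with potential and describes them by framed modules. The main estimate is proved in Section \ref{degrees}, along with Theorem \ref{main1}. The other three theorems are proved in Section \ref{applications}.

\section{Scattering diagrams and theta functions}\label{general}

\subsection{Wall functions}
Let $N$ be a lattice with a basis $\s=\{s_1,\dots,s_r\}$ and an integral skew-symmetric form $\{\ ,\ \}$. Let $M$ be the dual lattice, with dual basis $s_i^*$, and put $p^*(d)=\{d,\cdot\}\in M$. We order $N$ coordinatewise, and write $N^\oplus=\{d\ge0\}$ and $N^+=N^\oplus\setminus\{0\}$. The letter $n$ always denotes a primitive element of $N^+$.

The space $\prod_{d\in N^+}\C x^d$ carries two Lie brackets:
\[
\mathfrak g\colon\ [x^d,x^e]=\{e,d\}\,x^{d+e},\qquad
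\mathfrak h\colon\ [x^d,x^e]=(-1)^{\{d,e\}}\{d,e\}\,x^{d+e}.
\]
The signs are chosen to match Hall products in which the subobject is written first. For $\theta\in M_\R$, every element $g$ of either pro-unipotent group factors uniquely as
\[
g=g_{\theta,+}\,g_{\theta,0}\,g_{\theta,-},
\]
where the logarithms of the factors are supported on $\theta>0$, $\theta=0$ and $\theta<0$. A consistent scattering diagram is the same thing as such an element $g$, the wall-crossing at $\theta$ being $g_{\theta,0}$; see \cite{KS} and \cite[Section 2]{Mou}.

We call $\theta$ \textit{generic} if $\theta^\perp\cap N=0$, and \textit{generic in $n^\perp$} if $\theta^\perp\cap N=\Z n$. In the second case $\log g_{\theta,0}=\sum_k a_kx^{kn}$. For $\mathfrak g$ we define the \textit{wall function} at $\theta$ by
\begin{equation}\label{wallfunction}
f_\theta=\exp\Big(\sum_{k\ge1}k\,a_k\,x^{kn}\Big).
\end{equation}

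Let $d\in N^\oplus$. We say that $\theta$ is \textit{$d$-close} to $q\in M_\R$ if $\theta(e)q(e)>0$ whenever $0\le e\le d$ and $q(e)\neq0$. All points near enough to $q$ have this property. An identity holds \textit{to order $d$} if it holds modulo all $x^e$ with $e\not\le d$.

Suppose that $\theta$ is $d$-close to $q$, and let $g_{q,0}=b_+b_0b_-$ be the factorization with respect to $\theta$. Uniqueness of factorizations gives, to order $d$,
\begin{equation}\label{refine}
g_{\theta,+}=g_{q,+}\,b_+,\qquad g_{\theta,0}=b_0 .
\end{equation}

\subsection{Initial data}\label{initial}
The \textit{initial data} of $g$ is the series $\psi(g)$ whose coefficient at $x^d$ is the coefficient of $x^d$ in $\log g_{p^*(d),0}$. The map $\psi$ is a bijection \cite[Proposition 3.3.2]{KS}. For $\mathfrak g$, applying \eqref{wallfunction} to the terms of $\psi(g)$ on the ray through $n$ defines the \textit{incoming wall function} $f_n$.

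Put $\Li_2(cx^d)=\sum_{k\ge1}c^kx^{kd}/k^2$. The diagram $\D_\s$ has initial data $-\sum_i\Li_2(-x^{s_i})$ in $\mathfrak g$, so that $f_{s_i}=1+x^{s_i}$ and all other $f_n$ equal $1$. The diagram $\D^{\mathrm{In}}_\s$ has initial data $\sum_i\Li_2(x^{s_i})$ in $\mathfrak h$.

Given $\gamma_1,\dots,\gamma_l\in N^+$, let $\pi\colon\Z^l\to N$ send the standard basis $\tilde\s$ to these vectors, and give $\Z^l$ the pulled back form. For $\lambda\in(\C^*)^l$, the map $x^e\mapsto\lambda^ex^{\pi(e)}$ is a homomorphism for both brackets. We call it a \textit{specialization} with coefficients $\lambda$.

\begin{lemma}\label{psi}
The following statements hold for both $\mathfrak g$ and $\mathfrak h$.
\begin{enumerate}
\item If $\theta$ is generic in $n^\perp$ and $Kn$-close to $p^*(n)$, then $\psi(g)$ and $\log g_{\theta,0}$ have the same coefficient at $x^{kn}$ for $k\le K$.
\item If $c$ is central, that is, supported on $\ker p^*$, then $\psi(g\exp c)=\psi(g)+c$.
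\item The map $\psi$ commutes with specializations.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $q=p^*(n)$. If $q(e)=0$ and $e+e'\in\Z n$, then $\{e,e'\}=0$. So on the subalgebra supported on $q^\perp$, projection to the ray through $n$ is a homomorphism to an abelian Lie algebra. It kills $b_\pm$, and the claim follows from \eqref{refine}.

(ii) Split $c$ according to the sign of $p^*(d)$ and distribute the three parts among the three factors of $g$.

(iii) A specialization maps the factorization with respect to $\theta\circ\pi$ to the factorization with respect to $\theta$. Moreover $p^*(e)=p^*(\pi(e))\circ\pi$ for all $e\in\Z^l$.
\end{proof}

\subsection{Broken lines}\label{broken}
Let $g\in\exp\mathfrak g$. Consider series in the monomials $z^mx^d$, with $m\in M$ and $d\in N^\oplus$, completed with respect to $d$. The \textit{direction} of $z^mx^d$ is $q=m+p^*(d)$. The Lie algebra $\mathfrak g$ acts by derivations, $x^e$ sending $z^mx^d$ to $q(e)z^mx^{d+e}$. For $\theta$ generic in $n^\perp$ we get
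\begin{equation}\label{action}
g_{\theta,0}(z^mx^d)=z^mx^df_\theta^{\,q(n)}.
\end{equation}
The monomials $t^d=z^{-p^*(d)}x^d$ are invariant. They are the principal coefficients.

A \textit{section} is a family $(Z_\theta)$ of series, indexed by generic $\theta$, such that $g_{\theta,+}(Z_\theta)$ does not depend on $\theta$. Sections form an algebra. We identify a section with its value in the positive chamber $\mathcal C^+=\{\theta\mid\theta(s_i)>0\text{ for all }i\}$.

A \textit{broken line} for $m$ is a path $(-\infty,0]\to M_\R$ with finitely many linear segments and a generic end point. Each segment carries a monomial $cz^mx^d$ and has velocity $-q$, where $q$ is the direction of that monomial. The first monomial is $z^m$. A bend occurs at a point $\theta'\in n^\perp$ with $q(n)\ne0$, and multiplies the monomial by a non-constant term of $f_{\theta'}^{|q(n)|}$.

A broken line meets each hyperplane $n^\perp$ transversally, and only at points generic in $n^\perp$. Indeed, the condition $\theta^\perp\cap q^\perp\cap N=0$ holds at the end point. It is preserved along a segment, and also at a bend, because a bend on $n^\perp$ does not change $q(n)$.

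Let $\vartheta_{m,\theta}$ be the sum of the final monomials of the broken lines for $m$ which end at $\theta$. The family $\vartheta_m=(\vartheta_{m,\theta})$ is a section, by a theorem of Carl--Pumperla--Siebert; see \cite[Theorem 3.5]{GHKK}. The next lemma is the argument of \cite[Proposition 6.4]{GHKK}.

\begin{lemma}\label{extract}
Let $Z$ be a section with values in $z^m\C[[N^\oplus]]$. Then $Z=\sum_d\alpha_d\,t^d\vartheta_{m+p^*(d)}$, where $\alpha_d$ is the coefficient of $z^mx^d$ in $Z_\theta$ for any generic $\theta$ which is $d$-close to $q=m+p^*(d)$.
\end{lemma}

\begin{proof}
The series $t^d\vartheta_{m+p^*(d)}$ equals $z^mx^d$ plus higher terms. So an expansion exists at one generic point, and hence at all of them.

Now let $\theta$ be as stated. A broken line which ends at $\theta$ and contributes to $z^mx^d$ has its last segment on the ray $\theta+\R_{\ge0}q$. A last bend would lie on some $n^\perp$ with $n\le d$ and $q(n)\neq0$. But $\theta(n)$ and $q(n)$ have the same sign, so the ray misses $n^\perp$. Only the unbent line of $t^d\vartheta_q$ remains.
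\end{proof}

\section{Review of stability and Donaldson--Thomas scattering diagrams}\label{review}

\subsection{Stability scattering diagrams}
Let $Q$ be a finite quiver with vertices $1,\dots,r$ and $a_{ij}$ arrows from $i$ to $j$. Put $\{s_i,s_j\}=a_{ij}-a_{ji}$. A potential $\w$ is a formal linear combination of cycles of length at least three, and $J$ is its completed Jacobian algebra over $\C$ \cite{DWZ}. For now $J$ may be infinite dimensional.

A \textit{module} is a finite dimensional nilpotent representation of $Q$ which satisfies the relations of $J$. We write $S_i$ for the simple modules, and often write $V$ for $\dv V$ inside linear and bilinear forms. The symbols $\hom$ and $\ext$ denote the dimensions of $\Hom$ and $\Ext^1$. For all modules $U$ and $V$,
\begin{equation}\label{euler}
\{U,V\}=\ext(U,V)-\hom(U,V)-\ext(V,U)+\hom(V,U).
\end{equation}
This is \cite[Theorem 7.6]{JS}. It extends to formal potentials, since sufficiently long paths act by zero on all extensions between $U$ and $V$.

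A module $V$ is \textit{$\theta$-semistable} if $\theta(V)=0$ and $\theta(V')\le0$ for all submodules $V'$. These modules form an abelian category, whose simple objects are the \textit{$\theta$-stable} modules.

The stability scattering diagram $\D_{\s,\w}$ is the element $g\in\exp\mathfrak g$ obtained by applying Joyce's integration map to the stack of all modules. Its factor $g_{\theta,0}$ is the integral of the stack of $\theta$-semistable modules; see \cite{Br} and \cite[Section 3.3]{Mou}. In particular, for $\theta$ generic in $n^\perp$, the coefficient of $x^n$ in $\log g_{\theta,0}$ is the Euler characteristic of the moduli space of $\theta$-stable modules of dimension $n$.

The following is a perturbed form of a notion from \cite{Br}.

\begin{definition}
A module of dimension $d\in\Z_{>0}n$ is \textit{self-stable} if it is $\theta$-stable for some $\theta$ which is generic in $n^\perp$ and $d$-close to $p^*(n)$.
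\end{definition}

We may replace $\theta$ here by $p^*(n)+\epsilon\theta$ for a small general $\epsilon>0$. This keeps the signs of $\theta$ on all $0\le e\le d$, and makes $\theta$ close to $p^*(n)$ to any prescribed order.

\subsection{Framings}
We describe sections by adding a vertex, as in \cite{Nag,Br,DaMa}. A \textit{framing} is a quiver with potential which has one extra vertex $\infty$, has no loop there, and restricts to $(Q,\w)$ on the other vertices. Its \textit{index} is $m=\{s_\infty,\cdot\}|_N\in M$.

For generic $\theta\in M_\R$, let $\mathcal P^\theta_d$ be the moduli space of framed modules of dimension $d+s_\infty$ which are stable for the extension of $\theta$ with value $-\theta(d)$ at $s_\infty$. Stability means that $\theta<0$ on the non-zero submodules which vanish at $\infty$, and $\theta>0$ on the non-zero quotients which vanish at $\infty$.

\begin{proposition}\label{section}
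The series $Z_\theta=z^m\sum_d\chi(\mathcal P^\theta_d)\,x^d$ form a section for $\D_{\s,\w}$.
\end{proposition}

\begin{proof}
Let $\hat g$ be the stability scattering diagram of the framing. We work to order $e+s_\infty$ for an arbitrary $e\in N^\oplus$. The elements $x^{d+s_\infty}$ then span an abelian ideal, and $\hat g$ equals $g$ modulo this ideal. Under $x^{d+s_\infty}\mapsto z^mx^d$, the adjoint action of $\mathfrak g$ on the ideal becomes the action of Section \ref{broken}.

Fix a generic $\theta$, and factor $\hat g$ with respect to the extension of $\theta$ with value $\tau$ at $s_\infty$. For $\tau\ll0$ the positive factor is $g_{\theta,+}$. When $\tau$ increases through $-\theta(d)$, that factor is multiplied on the right by $\exp(\chi(\mathcal P^\theta_d)x^{d+s_\infty})$, by \eqref{refine}. For $\tau\gg0$ the negative factor is $g_{\theta,-}$. Therefore
\[
\hat g=g_{\theta,+}\exp(Z_\theta)\,g_{\theta,-}.
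\]
It follows that $g_{\theta,+}(Z_\theta)=\log(\hat gg^{-1})$, which does not depend on $\theta$.
\end{proof}

Let $\theta$ be generic in $n^\perp$. A \textit{$\theta$-pair at $i$} is a $\theta$-semistable module $V$ together with a linear form $u\colon V_i\to\C$ which vanishes on no non-zero submodule $V'$ with $\theta(V')=0$. Let $\mathcal H_{k}$ be the moduli space of $\theta$-pairs at $i$ of dimension $kn$. We recover Bridgeland's description of wall functions in dual form.

\begin{corollary}\label{pairs}
We have $f_\theta^{\,n_i}=\sum_{k\ge0}\chi(\mathcal H_k)\,x^{kn}$. In particular $f_\theta$ has integer coefficients.
\end{corollary}

\begin{proof}
Use the framing by a single arrow $i\to\infty$, which has index $-s_i^*$. Work to order $Kn$. Choose generic points $\theta^\pm$ which are $Kn$-close to $\theta$ and satisfy $\pm\theta^\pm(n)>0$. By Proposition \ref{section} and \eqref{refine}, we have $Z_{\theta^-}=g_{\theta,0}(Z_{\theta^+})$.

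For $1\le k\le K$ the space $\mathcal P^{\theta^-}_{kn}$ is empty, because the quotient by $S_\infty$ destabilizes. On the other side, $\mathcal P^{\theta^+}_{kn}=\mathcal H_k$. Comparing the terms with $d\in\Z n$ by \eqref{action} gives the formula. Integrality follows since $\gcd(n_1,\dots,n_r)=1$.
\end{proof}

\subsection{Donaldson--Thomas scattering diagrams}\label{dtreview}
Let $\w$ be polynomial. Integration with Behrend weights gives an element $g^{\mathrm{DT}}\in\exp\mathfrak h$, which is the diagram $\D^{\mathrm{DT}}_{\s,\w}$; see \cite{JS} and \cite[Section 5.2]{Mou}. For $\theta$ generic in $n^\perp$, define $\Omega_\theta(kn)$ and $\Omega(d)$ by
\[
\log g^{\mathrm{DT}}_{\theta,0}=\sum_k\Omega_\theta(kn)\Li_2(x^{kn}),\qquad
\psi(g^{\mathrm{DT}})=\sum_d\Omega(d)\Li_2(x^d).
\]
If there is no loop at $i$, then $\Omega(s_i)=1$ and $\Omega(ks_i)=0$ for $k\ge2$.

We use two known facts. The first is the analogue of Corollary \ref{pairs}, which has the same proof; compare \cite[Corollary 7.24]{JS}. Up to sign, the Behrend-weighted Euler characteristics of the spaces $\mathcal H_k$ are the coefficients of
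\begin{equation}\label{product}
\prod_{k\ge1}\big(1-(-1)^{kn_i}x^{kn}\big)^{kn_i\Omega_\theta(kn)}.
\end{equation}

For the second, let $d=kn$. Let $\mathcal M_d$ be the coarse moduli space of all $\theta$-semistable representations of $Q$ of dimension $d$, with no relations or nilpotency imposed. If it has a stable point, let $\mathcal B_d$ be the perverse sheaf of vanishing cycles of $\operatorname{Tr}\w$ on its intersection complex. Otherwise put $\mathcal B_d=0$.

\begin{theorem}[Davison--Meinhardt; {\cite{DM1}, \cite[Theorem A]{DM2}}]\label{bps}
The number $\Omega_\theta(d)$ is the Euler characteristic of the restriction of $\mathcal B_d$ to the nilpotent locus of $\mathcal M_d$.
\end{theorem}

\section{Degrees of wall functions}\label{degrees}

In this section we bound every wall function in terms of an arbitrary test module $Y$. When $J$ is finite dimensional, the projectives can serve as test modules.

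\subsection{The main estimate}
Define $\delta_Y\in M$ by $\delta_Y(s_i)=\hom(Y,S_i)-\ext(Y,S_i)$. By the long exact sequence, the function $\hom(Y,-)-\ext(Y,-)$ is superadditive on short exact sequences. Hence
\begin{equation}\label{delta}
\hom(Y,V)-\ext(Y,V)\ge\delta_Y(V)\qquad\text{for every module }V.
\end{equation}

Let $\theta\in M_\R$. The submodules of $Y$ on which $\theta$ is maximal are closed under sums and intersections. Let $Y'\subset Y''$ be the smallest and the largest of them, and put
\[
Y_\theta=Y''/Y',\qquad R_\theta=Y/Y''.
\]
Then $Y_\theta$ is $\theta$-semistable. Moreover $\theta>0$ on the non-zero quotients of $Y'$, and $\theta<0$ on the non-zero submodules of $R_\theta$.

\begin{lemma}\label{key}
Every $\theta$-semistable module $V$ satisfies
\[
\hom(Y_\theta,V)\ge\delta_Y(V)+\{R_\theta,V\}.
\]
\end{lemma}

\begin{proof}
Write $R=R_\theta$. Evaluating $\theta$ on images of morphisms shows that $\Hom(Y',V)=0$ and $\Hom(V,R)=0$. The first vanishing gives $\Hom(Y'',V)=\Hom(Y_\theta,V)$. So there is an exact sequence
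\[
0\to\Hom(R,V)\to\Hom(Y,V)\to\Hom(Y_\theta,V)\to\Ext^1(R,V)\to\Ext^1(Y,V).
\]
Together with \eqref{delta}, it yields
\[
\hom(Y_\theta,V)\ge\delta_Y(V)+\ext(R,V)-\hom(R,V).
\]
By \eqref{euler} and the second vanishing, $\ext(R,V)-\hom(R,V)=\{R,V\}+\ext(V,R)\ge\{R,V\}$.
\end{proof}

\begin{proposition}\label{degree}
Let $\theta$ be generic in $n^\perp$. Write $\dv Y_\theta=\ell n$, and suppose that
\[
\mu:=\delta_Y(n)+\{R_\theta,n\}>0 .
\]
\begin{enumerate}
\item A $\theta$-pair at $i$ of dimension $kn$ can exist only if $k\mu\le\ell n_i$.
\item The wall function $f_\theta$ is a polynomial in $x^n$, and $\mu\deg f_\theta\le\ell$.
\item There are only finitely many $\theta$-stable modules, and each is a quotient of $Y_\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $(V,u)$ be such a pair. The image of any morphism $Y_\theta\to V$ has $\theta=0$. So composition with $u$ embeds $\Hom(Y_\theta,V)$ in the dual of $(Y_\theta)_i$, which has dimension $\ell n_i$. Now apply Lemma \ref{key}.

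(ii) By (i) and Corollary \ref{pairs}, each $f_\theta^{\,n_i}$ is a polynomial of degree at most $\ell n_i/\mu$. Since $n$ is primitive, $f_\theta$ is a rational function. A positive power of it is a polynomial, so it is a polynomial too, and the bound follows.

(iii) By Lemma \ref{key}, every $\theta$-stable module receives a non-zero map from $Y_\theta$. Such a map is surjective. So the module is one of the finitely many composition factors of $Y_\theta$ in the category of $\theta$-semistable modules.
\end{proof}

\subsection{Incoming walls}
The term $\{R_\theta,n\}$ can have either sign. On an incoming wall it is non-negative. Indeed, suppose that $\theta$ is $(\dv Y)$-close to $p^*(n)$. Since $\theta(R_\theta)\le0$, we cannot have $\{n,R_\theta\}>0$. Thus
\begin{equation}\label{sign}
\mu\ge\delta_Y(n).
\end{equation}

\begin{theorem}\label{incoming}
Let $(Q,\w)$ be any quiver with potential, and let $Y$ be a module with $\delta_Y(n)>0$. Then $f_n$ is a polynomial with integer coefficients, and
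\[
\delta_Y(n)\,n_i\deg f_n\le\dim Y_i\qquad\text{for all }i.
\]
There are finitely many self-stable modules with dimension vector in $\Z_{>0}n$, and they are subquotients of $Y$.
\end{theorem}

\begin{proof}
Fix $K$, and choose $\theta$ generic in $n^\perp$ and $(Kn+\dv Y)$-close to $p^*(n)$. We have $\ell n_i\le\dim Y_i$. So by \eqref{sign}, Proposition \ref{degree}(ii) and Corollary \ref{pairs}, the first assertion holds with $f_\theta$ in place of $f_n$. By Lemma \ref{psi}(i), these two series agree to order $Kn$. Since $K$ is arbitrary, the assertion holds for $f_n$.

A self-stable module on the ray through $n$ is $\theta$-stable for some $\theta$ as above. By Proposition \ref{degree}(iii) it is a stable composition factor of $Y_\theta$. Only finitely many modules $Y_\theta$ occur, since $Y'$ and $Y''$ depend only on how $\theta$ orders the dimension vectors of the submodules of $Y$.
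\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The projective $P_j$ is a module, and $\delta_{P_j}=s_j^*$. Theorem \ref{incoming}, applied for each $j$ with $n_j>0$, gives polynomiality and the bound. The bound is trivial when $n_j=0$. Taking $i=j$ shows that $f_n=1$ unless $n_i^2\le c_{ii}$ for all $i$.

Factor each non-trivial $f_n$ into terms $1+\lambda x^n$, and list all these factors as $1+\lambda_ax^{\gamma_a}$ for $a=1,\dots,l$. Then $\psi(g)=-\sum_a\Li_2(-\lambda_ax^{\gamma_a})$. By Lemma \ref{psi}(iii) and the injectivity of $\psi$, the element $g$ is the specialization of $\D_{\tilde\s}$ with coefficients $\lambda_a$.
\end{proof}

\subsection{The estimate along broken lines}
For $m\in M_\R$, let $F_Y(m)$ be the maximum of $-m(R)$ over all quotients $R$ of $Y$. This is a non-negative convex piecewise linear function. Up to the sign of $m$, it is Fei's dual tropical $F$-polynomial \cite{Fei}. The next result is a form of convexity along broken lines, an idea from \cite[Section 8]{GHKK}.

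\begin{proposition}\label{convex}
Let a broken line for $m$ in $\D_{\s,\w}$ end at $\theta$ with a monomial $cz^mx^d$ of direction $q$. Then
\[
\delta_Y(d)-q(R_\theta)\le F_Y(m).
\]
\end{proposition}

\begin{proof}
Consider $E=\delta_Y(d)-q(R_\theta)$ along the line, where $d$, $q$ and $\theta$ now denote the current values. On the first segment $E=-m(R_\theta)\le F_Y(m)$. It changes only at finitely many crossings of hyperplanes $n^\perp$. We show that it does not increase at a crossing, using the numbers $\ell$ and $\mu$ of the crossing point.

Just on the positive side of $n^\perp$ we have $R_\theta=Y/Y''$, and just on the negative side $R_\theta=Y/Y'$. The two dimension vectors differ by $\ell n$. The line has velocity $-q$, so this change lowers $E$ by $|q(n)|\ell$.

If the line also bends by a term $x^{kn}$ of $f_\theta^{|q(n)|}$, then $E$ rises by
\[
k\delta_Y(n)-k\{n,R_\theta\}=k\mu.
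\]
We have $k\mu\le|q(n)|\ell$. This is clear for $\mu\le0$, and for $\mu>0$ it follows from Proposition \ref{degree}(ii).
\end{proof}

\section{Applications}\label{applications}

In Sections \ref{cluster} and \ref{dt} the algebra $J$ is finite dimensional. We put $Y=\bigoplus_jP_j$ unless another test module is named, and write $\dv J$ for its dimension vector.

\subsection{In cluster theory}\label{cluster}
Write $F=F_Y$ and $|d|=\delta_Y(d)=\sum_jd_j$.

\begin{proof}[Proof of Theorem \ref{main2}(i) and (ii)]
For $\theta\in\mathcal C^+$ we have $R_\theta=0$. By Proposition \ref{convex}, every monomial $z^mx^d$ of $\vartheta_m$ then satisfies $|d|\le F(m)$. The coefficients are integers by Corollary \ref{pairs}. This proves (i). The elements $t^d\vartheta_m$ have distinct lowest monomials, so they are linearly independent.

Lemma \ref{extract} gives an expansion with integer coefficients
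\begin{equation}\label{multiply}
\vartheta_m\vartheta_{m'}=\vartheta_{m+m'}+\sum_{d\ne0}\alpha_d\,t^d\vartheta_{q},\qquad q=m+m'+p^*(d).
\end{equation}
Suppose that $\alpha_d\ne0$. Choose a generic $\theta$ so near to $q$ that it is $d$-close to $q$ and $-q(R_\theta)=F(q)$. There are broken lines for $m$ and $m'$ which end at $\theta$ and whose final monomials have product proportional to $z^{m+m'}x^d$. Adding their two inequalities from Proposition \ref{convex} gives
\begin{equation}\label{filtration}
|d|+F(q)\le F(m)+F(m').
\end{equation}
Since $F\ge0$, the sum \eqref{multiply} is finite. So the theta functions span a $\Z[t]$-algebra.

Cover $M_\R$ by finitely many rational polyhedral cones on which $F$ is linear. Choose a finite set of generators for the monoid of lattice points in each cone. We claim that their theta functions generate the algebra. If $m$ and $m'$ lie in a common cone, \eqref{filtration} shows that every term with $d\ne0$ in \eqref{multiply} has $F(q)<F(m+m')$. The claim follows by induction on the value of $F$, and for a fixed value on the number of generators needed to write a lattice point.
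\end{proof}

Let $I_i$ be the injective hull of $S_i$, so that $\Hom(V,I_i)=V_i^*$. Consider a radical morphism
\[
\varphi\colon I^0=\bigoplus_aI_{i_a}\longrightarrow I^1=\bigoplus_bI_{j_b}.
\]
Its entries are represented by linear combinations $\varphi_{ba}$ of paths of positive length from $j_b$ to $i_a$. Its \textit{index} is $m=\sum_bs_{j_b}^*-\sum_as_{i_a}^*$. With $X=\ker\varphi$, its Caldero--Chapoton function is
\[
\CC(\varphi)=z^m\sum_d\chi(\Gr_dX)\,x^d,
\]
where $\Gr_dX$ is the variety of submodules of dimension $d$. Every module $X$ arises in this way, from its minimal injective copresentation.

We attach a framing to $\varphi$. Add arrows $u_a\colon i_a\to\infty$ and $v_b\colon\infty\to j_b$. Composing paths from left to right, take the potential
\[
\w+\sum_{a,b}v_b\,\varphi_{ba}\,u_a .
\]
This framing has index $m$. A framed module of dimension $d+s_\infty$ on which all $v_b$ vanish is a $J$-module $V$ with a morphism $u\colon V\to I^0$. The relations of the arrows $v_b$ say exactly that $u$ has image in $X$.

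\begin{definition}
We put $\mathcal P_d(\varphi)=\mathcal P^\theta_d$ for this framing, where $\theta$ is generic and $(d+\dv J)$-close to $m+p^*(d)$.
\end{definition}

The proof below shows that the Euler characteristic of this space does not depend on $\theta$.

\begin{proof}[Proof of Theorem \ref{main2}(iii)]
Let $\theta\in\mathcal C^+$ be generic. A framed module is then stable exactly when it has no non-zero submodule vanishing at $\infty$. Its socle is therefore $S_\infty$, so all $v_b$ vanish and $u$ is injective. Thus $\mathcal P^\theta_d$ is identified with $\Gr_dX$, and the section of Proposition \ref{section} is $\CC(\varphi)$. Lemma \ref{extract} gives the stated expansion, with the sum taken over all $d$.

It remains to show that $\mathcal P_d(\varphi)$ is empty unless $d\le\dv X$. Regard $P_j$ as a framed module. It has no extensions by $S_i$ for $i\ne\infty$, and $\Ext^1(P_j,S_\infty)=\Hom(P_j,X)$ by the description above. So over the framed algebra
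\[
\delta_{P_j}=s_j^*-(\dim X_j)\,s_\infty^* .
\]
Apply Lemma \ref{key} to the test module $P_j$ and a point of $\mathcal P_d(\varphi)$. As $\theta$ is generic, $(P_j)_\theta=0$. With $q=m+p^*(d)$ we obtain
\[
0\ge d_j-\dim X_j-q(R_\theta).
\]
Since $\theta(R_\theta)\le0$, closeness gives $q(R_\theta)\le0$. Hence $d_j\le\dim X_j$.
\end{proof}

\subsection{In Donaldson--Thomas theory}\label{dt}
Here $\w$ is polynomial.

\begin{proposition}\label{positive}
Let $\theta$ be generic in $n^\perp$ and $(\dv J)$-close to $p^*(n)$, and let $d=kn$.
\begin{enumerate}
\item The number $\Omega_\theta(d)$ is a non-negative integer. It is positive if there is a $\theta$-stable module of dimension $d$.
\item If $n_i>0$ and there is no $\theta$-pair at $i$ of dimension $d$, then $\Omega_\theta(d)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\mathcal M_d$ has a stable point. Fix $i$ with $n_i>0$. Let $\widetilde{\mathcal H}$ be the moduli space of $\theta$-pairs at $i$ of dimension $d$, with no relations or nilpotency imposed. It is smooth, and it is projective and surjective over $\mathcal M_d$ \cite{ER}. By the decomposition theorem, a shift of the intersection complex of $\mathcal M_d$ is a summand of the direct image of the constant sheaf.

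Vanishing cycles commute with proper direct images. So $\mathcal B_d$ is supported on the image of the critical locus of $\operatorname{Tr}\w$ in $\widetilde{\mathcal H}$. That locus consists of the pairs which satisfy the Jacobian relations. Now (ii) follows from Theorem \ref{bps}.

Let $\mathfrak m$ be the arrow ideal of the uncompleted Jacobian algebra. Since $J$ is finite dimensional, $\mathfrak m^p=\mathfrak m^{2p}$ for some $p$. On the scheme of representations satisfying the relations, the matrix entries of the elements of $\mathfrak m^p$ therefore generate an idempotent ideal. Its zero set is the nilpotent locus, which is thus open and closed. The same is then true in the support of $\mathcal B_d$.

By \eqref{sign} and Proposition \ref{degree}(iii), there are finitely many $\theta$-stable modules. So the nilpotent part of the support of $\mathcal B_d$ consists of finitely many isolated points. A perverse sheaf supported at a point is a vector space in degree zero, which gives $\Omega_\theta(d)\in\Z_{\ge0}$. At a stable module, $\mathcal M_d$ is smooth and $\operatorname{Tr}\w$ has an isolated critical point. The dimension of the vector space there is the Milnor number, which is positive.
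\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We may assume that $n_i,n_j>0$. Fix $K$, and choose $\theta$ generic in $n^\perp$ and $(Kn+\dv J)$-close to $p^*(n)$. Apply \eqref{sign} and Proposition \ref{degree}(i) to $P_j$. They show that a $\theta$-pair at $i$ of dimension $kn$ can exist only if $kn_j\le c_{ij}$.

By Proposition \ref{positive}, the product \eqref{product} is therefore finite and has non-negative exponents. Its degree in $x^n$ is $n_i\sum_kk^2\Omega_\theta(kn)$. Its leading coefficient is non-zero, so a $\theta$-pair exists in this degree. Hence
\[
n_in_j\sum_kk^2\,\Omega_\theta(kn)\le c_{ij}.
\]
By Lemma \ref{psi}(i), we have $\Omega(kn)=\Omega_\theta(kn)$ for $k\le K$. Letting $K$ grow proves the non-negativity and the bound. In particular only finitely many $\Omega(d)$ are non-zero, and the last assertion follows from Lemma \ref{psi}(iii).
\end{proof}

Because no cancellation occurs, the incoming walls detect every self-stable module. This gives a converse to Bridgeland's method of comparing the two diagrams \cite{Br}.

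\begin{corollary}\label{criterion}
Let $Q$ have no loops, and let $\w$ be a Jacobi-finite polynomial potential. There are finitely many self-stable modules, and the following statements hold.
\begin{enumerate}
\item $\D^{\mathrm{DT}}_{\s,\w}=\D^{\mathrm{In}}_\s$ if and only if every self-stable module is simple.
\item The two diagrams differ by a central element if and only if every non-simple self-stable module has dimension vector in $\ker p^*$.
\end{enumerate}
\end{corollary}

\begin{proof}
Finiteness follows from Theorem \ref{incoming}. The initial data of the two diagrams agree on the rays through the $s_i$. Consider another ray. By Proposition \ref{positive} and Lemma \ref{psi}(i), a self-stable module of dimension $d$ gives $\Omega(d)>0$. Conversely, $\Omega(d)\ne0$ gives a semistable module whose stable factors are self-stable. So the initial data differ exactly on the rays which carry a non-simple self-stable module. Now use Lemma \ref{psi}(ii) and the injectivity of $\psi$.
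\end{proof}

\subsection{Examples}
For $k\ge3$, let $Q_k$ be the quiver with arrows
\[
a_1,a_2\colon1\to2,\qquad b_1,\dots,b_k\colon2\to3,\qquad c_1,\dots,c_k\colon3\to1 .
\]
Put $n=(1,1,1)$. Then $p^*(n)=(k-2)(s_1^*-s_2^*)$, so $n$ is not central.

\begin{proposition}\label{triangle}
For every potential on $Q_k$ there is a self-stable module of dimension $n$, and the coefficient of $x^n$ in $f_n$ is positive.
\end{proposition}

\begin{proof}
Choose $\theta$ generic in $n^\perp$ with $\theta(s_1)>0$ and $\theta(s_3)>0$. It is $n$-close to $p^*(n)$. A stable module of dimension $n$ contains neither $S_1$ nor $S_3$, so $(a_1,a_2)\ne0$ and $c=(c_1,\dots,c_k)\ne0$. Nilpotency then forces all $b_i$ to vanish. Conversely, every such representation is stable.

The only remaining relations are the derivatives of the cubic part of $\w$ with respect to the $b_i$. So the moduli space is
\[
\{([a_1:a_2],[c])\in\mathbb P^1\times\mathbb P^{k-1}\mid(a_1A_1+a_2A_2)\,c=0\}
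\]
for two $k\times k$ matrices $A_1$ and $A_2$. Let $\rho(p)$ be the corank of this pencil at $p\in\mathbb P^1$, and let $\rho_0$ be its generic value. The Euler characteristic of the moduli space is
\[
2\rho_0+\sum_p(\rho(p)-\rho_0).
\]
This is positive, because the determinant vanishes somewhere. Now apply Lemma \ref{psi}(i).
\end{proof}

\begin{proposition}\label{finite}
The quiver $Q_3$ has a non-degenerate Jacobi-finite polynomial potential.
\end{proposition}

\begin{proof}
We first exhibit one Jacobi-finite potential. Put $a_3=-a_1-a_2$ and $a=a_1-a_2$. Any two of $a,a_1,a_2,a_3$ are linearly independent. Define
\[
\xi_{ij}=c_i\,a\,b_j,\qquad\xi_i=\xi_{ii},\qquad\sigma=\xi_1+\xi_2+\xi_3,\qquad
\w_0=\sum_{i=1}^3a_ib_ic_i-\tfrac12\sigma^2 .
\]
With $y=\sum_ib_i\sigma c_i$, the relations are
\[
a_ib_i=ab_i\sigma,\qquad c_ia_i=\sigma c_ia,\qquad b_1c_1-b_3c_3=y,\qquad b_2c_2-b_3c_3=-y .
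\]
The first two give $c_ia_ib_j=\sigma\xi_{ij}$ and $c_ia_jb_j=\xi_{ij}\sigma$.

For $i\ne j$, write $a=\alpha a_i+\beta a_j$. Then $\xi_{ij}=\alpha\sigma\xi_{ij}+\beta\xi_{ij}\sigma$, so $\xi_{ij}=0$ by completeness. For $i=j$ we get $\sigma\xi_i=\xi_i\sigma$. It follows that $\xi_1,\xi_2,\xi_3$ generate a dense subalgebra $A$ of the algebra of cycles at the vertex $3$, and that $\sigma$ is central in $A$.

For $j\ne i$ we have $b_ic_i=b_jc_j+\kappa y$ for a scalar $\kappa$. Hence
\[
\xi_i^2=c_ia\,(b_jc_j+\kappa y)\,ab_i=\kappa\sigma\xi_i^2,
\]
and so $\xi_i^2=0$.

Put $\eta=\xi_1+\xi_2$. The relation $\xi_3^2=0$ reads $\eta^2=2\sigma\eta-\sigma^2$. The element $\eta^2=\xi_1\xi_2+\xi_2\xi_1$ commutes with $\xi_1$, so $\sigma[\xi_1,\xi_2]=0$. Thus $\sigma$ annihilates the commutator ideal of $A$. That ideal contains $\sigma^4$, because the three $\xi_i$ have square zero. So $\sigma^5=0$.

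The algebra $A/\sigma A$ is a quotient of the exterior algebra on $\xi_1$ and $\xi_2$. Therefore $\dim A\le20$. Every path of length at least two consists of a cycle at $3$ and at most two arrows at each end. So the Jacobian algebra of $\w_0$ has finite dimension, say $D$.

The condition $\dim J/\mathfrak m^{D+1}\le D$ is Zariski open in finitely many coefficients of the potential. It holds at $\w_0$, and it implies that $J$ is finite dimensional. By \cite[Corollary 7.4]{DWZ}, non-degeneracy holds outside the zero sets of countably many non-zero polynomials in the coefficients. So some potential is both Jacobi-finite and non-degenerate. By the finite determinacy theorem of Hua--Zhou \cite{HZ}, it is right-equivalent to a polynomial potential, which has the same two properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
The initial data of $\D_\s$ vanishes at the non-central class $n=(1,1,1)$. By Proposition \ref{triangle} and Lemma \ref{psi}(ii), the diagrams $\D_{\s,\w}$ and $\D_\s$ never differ by a central element. For the potential of Proposition \ref{finite}, the same conclusion holds for $\D^{\mathrm{DT}}_{\s,\w}$ and $\D^{\mathrm{In}}_\s$, by Proposition \ref{triangle} and Corollary \ref{criterion}(ii).
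\end{proof}

The quantum forms of the conjecture in \cite{Mou} specialize to the classical ones, so they fail as well. Our last example shows that Jacobi-finiteness is needed for the finiteness of self-stable modules.

\begin{example}
Take the oriented triangle with $3$, $4$ and $4$ arrows and any potential. The argument of Proposition \ref{triangle} gives self-stable modules of dimension $(1,1,1)$ parametrized by the zero set of four bilinear forms on $\mathbb P^2\times\mathbb P^3$. This set has dimension at least one. By Theorem \ref{incoming}, the quiver has no Jacobi-finite potential. Obstructions to Jacobi-finiteness are also studied by Chang--Tang \cite{CT}.
\end{example}

\end{document}
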